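\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ff}{\mathrm{I\!I}}
\newcommand{\ol}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Rigidity and total curvature of hypersurfaces]
{Rigidity and total curvature of hypersurfaces\\ in Cartan-Hadamard manifolds}
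\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Lipschitz hypersurface in a Cartan-Hadamard manifold $M^n$, $n\geq 3$, encloses only flat regions as soon as the curvature of $M$ vanishes on its tangent planes. This removes the convexity hypothesis from a rigidity theorem of Ghomi, whose full statement we also extend from $\CC^n$ to $\CC^{1,1}$ hypersurfaces. We then prove that every smooth closed hypersurface in $M^4$ has total absolute curvature at least $|\Sph^3|$, with equality only for boundaries of flat convex bodies. This solves a problem of Willmore-Saleemi and Gromov in dimension four. The main tools are the Einstein tensor, a weighted Chern-Gauss-Bonnet formula, and a Monge-Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

Following Ghomi \cite{ghomi}, we call $M$ a \emph{$\mathrm{CAT}^n(k_{\leq0})$ manifold} if it is a smooth, metrically complete, simply connected Riemannian $n$-manifold with sectional curvature $K\leq k\leq 0$, whose boundary, if any, has nonnegative second fundamental form with respect to the outward normal. Those without boundary are the \emph{Cartan-Hadamard} manifolds. Let $\Gamma$ be a closed (compact, connected, without boundary) hypersurface immersed in $M$. We say $\Gamma$ is \emph{Lipschitz}, or $\CC^{1,1}$, if its small pieces are graphs of functions of that class in smooth coordinates. In the latter case its second fundamental form $\ff$ exists almost everywhere, and $\Gamma$ is \emph{infinitesimally convex} if $\ff$ is almost everywhere semidefinite, with a sign that may vary. A \emph{region enclosed} by $\Gamma$ is a bounded component of $M\setminus\Gamma$ which is disjoint from $\partial M$. A \emph{convex body} is a compact convex set with interior points. A set is \emph{$k$-flat} (or \emph{flat}, if $k=0$) when all sectional curvatures at its points equal $k$.

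Ghomi \cite[Thm.~1.1]{ghomi} proved that if $n\geq3$, $\Gamma$ is $\CC^n$ and infinitesimally convex, and $K\equiv k$ on its tangent planes, then $\Gamma$ bounds a $k$-flat convex body. We show that the flatness is independent of any convexity.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a closed Lipschitz hypersurface immersed in a $\mathrm{CAT}^n(k_{\leq0})$ manifold, $n\geq3$. Suppose that $K\equiv k$ on the planes tangent to $\Gamma$ at almost every point. Then:
\begin{enumerate}
\item[(i)] Every region enclosed by $\Gamma$ is $k$-flat.
\item[(ii)] If $\Gamma$ is also $\CC^{1,1}$ and infinitesimally convex, then it is embedded and bounds a $k$-flat convex body.
\end{enumerate}
\end{theorem}

Results of this kind begin with the gap theorems of Greene-Wu \cite{gw} and Gromov \cite{bgs}. For strictly convex surfaces in dimension three, part (i) is due to Schroeder-Strake \cite{ss} and Ghomi-Spruck \cite{gs-rigidity}. After \cite{ghomi}, Ghomi-Hoisington-Raffaelli-Stavroulakis \cite{ghrs} treated $\CC^1$ convex surfaces when $n=3$ and $k=0$. Part (i) puts no condition on the shape or the topology of $\Gamma$, and in particular covers boundaries of arbitrary convex bodies. Part (ii) is the $\CC^{1,1}$ statement left open in \cite[Notes 2.3, 5.3]{ghomi}. Its models in constant curvature are the theorems of Chern-Lashof \cite{cl}, Sacksteder \cite{sacksteder}, and do Carmo-Warner \cite{dw}. For $\CC^{2,1}$ hypersurfaces in Cartan-Hadamard manifolds, the convexity in (ii) also follows from recent work of Ghomi \cite{ghomi-convexity}, who showed as well that infinitesimal convexity alone does not suffice.

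Our second result has no hypothesis on tangent planes. With $GK:=\det\ff$, the \emph{total curvature} and \emph{total absolute curvature} of $\Gamma$ are
$$
\GG(\Gamma):=\int_\Gamma GK,\qquad\qquad \tilde\GG(\Gamma):=\int_\Gamma|GK|.
$$
We write $|\cdot|$ for the volume of a region or a hypersurface. Chern-Lashof \cite{cl} showed that smooth closed hypersurfaces in $\R^n$ satisfy $\tilde\GG(\Gamma)\geq|\Sph^{n-1}|$, with equality exactly when $\Gamma$ is embedded and convex. Whether this persists in Cartan-Hadamard manifolds is a problem going back to Willmore-Saleemi \cite{ws} and Gromov \cite[p.~66]{bgs}. For $n=3$ it was settled in \cite{ghrs}, following the simply connected case in \cite[Cor.~1.3]{ghomi}. For $n\geq4$ the inequality itself has been open, even for convex hypersurfaces \cite{ghrs,ghomi-pinched}.

\begin{theorem}\label{thm:four}
Let $\Gamma$ be a smooth closed hypersurface immersed in a Cartan-Hadamard $4$-manifold. Then
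$$
\tilde\GG(\Gamma)\geq|\Sph^3|=2\pi^2,
$$
with equality if and only if $\Gamma$ is embedded and bounds a flat convex body.
\end{theorem}

For convex $\Gamma$, this inequality was known in hyperbolic space \cite{borbely}, when $K$ is constant near $\Gamma$ \cite{gst}, when the curvature tensor has nontrivial nullity \cite{ghomi-nullity}, and in pinched negative curvature if either $\Gamma$ is small or $-1\leq K\leq-1/\sqrt3$ \cite{ghomi-pinched}. It implies the Euclidean isoperimetric inequality \cite{kleiner,gs}, which was proved by Croke \cite{croke} for $n=4$, and has recently been obtained in higher dimensions \cite{cgw,openai}. We do not settle the total curvature problem for $n\geq5$; see Note \ref{note:five}.

In dimension three we obtain the equality case of \cite[Prop.~5.1]{ghomi}. This extends the main result of \cite{ghrs} from smooth surfaces and $k=0$ to $\CC^{1,1}$ surfaces and all $k\leq0$. Let $\Gamma_0$ be the boundary of the (closed) convex hull of $\Gamma$.

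\begin{corollary}\label{cor:three}
Let $\Gamma$ be a closed $\CC^{1,1}$ surface, of any genus, immersed in a Cartan-Hadamard $3$-manifold with $K\leq k\leq0$. Then $\tilde\GG(\Gamma)\geq4\pi-k|\Gamma_0|$, with equality if and only if $\Gamma$ is embedded and bounds a $k$-flat convex body.
\end{corollary}

Part (i) of Theorem \ref{thm:main} is proved in Section \ref{sec:einstein}, by integrating the Einstein tensor against the Hessian of a convex function. For part (ii), we study convex caps in Section \ref{sec:caps}, and bound their size in Section \ref{sec:model} with the Schur comparison theorem of \cite{ghomi}. In Section \ref{sec:four} we derive a Chern-Gauss-Bonnet formula which depends on a convex function, and make its interior term nonpositive, up to a small error, by solving a Monge-Amp\`ere equation. Theorem \ref{thm:four} and Corollary \ref{cor:three} follow in Section \ref{sec:absolute} by approximating the convex hull. Both equality cases rest on a quantitative form of Theorem \ref{thm:main}(i).

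\section{The Einstein Tensor}\label{sec:einstein}

Here we prove Theorem \ref{thm:main}(i). Let $g=\langle\cdot,\cdot\rangle$ be the metric of $M$. We denote unit normals of hypersurfaces by $\nu$, and set $\ff(X,Y):=\langle\nabla_X\nu,Y\rangle$. For an orthonormal basis $e_i$, let $K_{ij}:=K(e_i,e_j)$. Fix an interior point $o$ of $M$, and put $\rho_y:=\dist(y,\cdot)^2/2$ and $\rho:=\rho_o$. The map $\exp_o$ identifies $M$ with a closed star-shaped subset of $\R^n$. So $\rho$ is smooth, and $\nabla^2\rho\geq g$ by Hessian comparison. Set
$$
E:=\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\,g+\tbinom{n-1}{2}k\,g .
$$
By the contracted second Bianchi identity, $\operatorname{div}E=0$. For any orthonormal basis $e_1,\dots,e_n$,
\begin{equation}\label{eq:E}
E(e_1,e_1)=\sum_{2\leq i<j}(k-K_{ij})\geq0 .
\end{equation}
Thus $E$ is positive semidefinite, and $E(e_1,e_1)=0$ if and only if $K\equiv k$ on the planes orthogonal to $e_1$. Since $n\geq3$, a set is $k$-flat if and only if $\tr E$ vanishes on it. So Theorem \ref{thm:main}(i) is immediate from the next estimate.

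\begin{proposition}\label{prop:einstein}
Let $U$ be a region enclosed by a closed Lipschitz hypersurface $\Gamma$ immersed in a $\mathrm{CAT}^n(k_{\leq0})$ manifold. If $\Gamma$ lies within distance $r$ of $o$, then
$$
\Big(\int_U\tr E\Big)^2\leq r^2\int_\Gamma\tr E\,\int_\Gamma E(\nu,\nu).
$$
\end{proposition}

\begin{proof}
We have $\partial U\subset\Gamma$, so $\partial U$ has finite $(n-1)$-dimensional measure. Hence $U$ has finite perimeter, and the divergence theorem holds with respect to its reduced boundary $\partial^*U\subset\Gamma$ \cite[4.5.6, 4.5.11]{federer}. Two rectifiable sets have the same tangent planes almost everywhere on their intersection. So the outward normal $\nu$ of $\partial^*U$ is normal to $\Gamma$ almost everywhere. Since $E\geq0$, $\nabla^2\rho\geq g$, and $\operatorname{div}E=0$,
$$
\int_U\tr E\leq\int_U\langle E,\nabla^2\rho\rangle=\int_U\operatorname{div}(E\nabla\rho)=\int_{\partial^*U}E(\nabla\rho,\nu).
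$$
Furthermore $E(\nabla\rho,\nu)^2\leq E(\nabla\rho,\nabla\rho)E(\nu,\nu)\leq r^2(\tr E)E(\nu,\nu)$, again because $E\geq0$. The Cauchy-Schwarz inequality now completes the proof.
\end{proof}

The integration by parts above is the one behind the Pohozaev-Schoen identity \cite{schoen}. The sign of a shifted Einstein tensor is also used in \cite{ghomi-convexity}, along $\Gamma$, to obtain a maximum principle for the Newton tensor of $\Gamma$.

\begin{note}
In Theorem \ref{thm:main}(i), the enclosed regions cannot be replaced by the convex hull. Let $S$ be a rotationally symmetric Cartan-Hadamard surface which is flat outside a disk, but not inside it. Take a circle surrounding that disk, and let $\Gamma$ be a thin tube about this circle in $S\times\R^{n-2}$. Then $K$ vanishes near $\Gamma$, but not on its convex hull. The circle in $S$ also shows that $n\geq3$ is needed.
\end{note}

\section{Convex Caps}\label{sec:caps}

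In this section $\Sigma$ is a connected infinitesimally convex $\CC^{1,1}$ hypersurface without boundary immersed in $\R^{m+1}$, $m\geq2$. It need not be complete. We use height functions in the spirit of do Carmo-Lima \cite{dl}, but with no further regularity.

A \emph{height function} $h$ is the restriction to $\Sigma$ of a nonzero linear function. We call $h$ \emph{generic} if at each of its critical points the Gauss map is differentiable and $\ff$ is definite. These points are then isolated, and are strict local extrema. Almost every $h$ is generic, by the area formula for the locally Lipschitz Gauss map. A \emph{cap} of $h$ is a compact component $Q$ of a set $\{h\leq t\}$ such that $\partial Q:=Q\cap\{h=t\}$ is nonempty and contains no critical points. Caps persist under small perturbations of $h$ and $t$, and their boundaries vary continuously in the $\CC^1$ topology.

\begin{lemma}\label{lem:morse}
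Let $h$ be generic. If $\Sigma$ is compact, then $h$ has only one local minimum. If $Q$ is a cap of $h$, then $\partial Q$ is connected, and $h$ has only one critical point in $Q$.
\end{lemma}

\begin{proof}
Removing the finitely many critical points from $\Sigma$ or $Q$ leaves a connected set, since $m\geq2$. The flow of the locally Lipschitz field $-\nabla h$ carries each point of this set towards a local minimum, and the basin of each minimum is open. So there is only one minimum. Similarly, in $Q$ the flow of $\nabla h$ carries each noncritical point towards a local maximum or to a component of $\partial Q$, and each of these outcomes is an open condition. So only one occurs. Since $\partial Q\neq\emptyset$, the claim follows.
\end{proof}

A \emph{trisecant} of an immersed $\CC^1$ hypersurface $S$ in Euclidean space is a line which meets it transversally at three points that are distinct in the domain of the immersion. Trisecants persist under small $\CC^1$ perturbations.

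\begin{lemma}\label{lem:trisecant}
If $S$ is closed and has no trisecants, then it is embedded and convex.
\end{lemma}

\begin{proof}
Suppose that $x$ is a multiple point, and let $y$ be a farthest point of $S$ from $x$. The line $xy$ is transversal to $S$ at $y$, and almost every nearby line through $x$ is a trisecant. So $S$ is embedded. If the domain it bounds is not convex, then some segment joins two interior points through an exterior point. By Sard's theorem, a small translation makes the line of that segment transversal to $S$, which again yields a trisecant.
\end{proof}

\begin{lemma}\label{lem:slices}
\textup{(a)} The boundary of any cap has no trisecants in its hyperplane. \textup{(b)} If $\Sigma$ is compact, then it has no trisecants.
\end{lemma}

\begin{proof}
For each $m$, (a) implies (b). Indeed, after a perturbation, a trisecant of $\Sigma$ lies in a hyperplane $\{h=t\}$, where $h$ is generic and $t$ is a regular value, and then $\{h\leq t\}$ is a cap by Lemma \ref{lem:morse}. Next, for $m\geq3$, (b) in dimension $m-1$ implies (a). Indeed, after a perturbation, $h$ is generic, so $\partial Q$ is connected. By the coarea formula we may also assume that $\ff$ exists and is semidefinite at almost all points of $\partial Q$. Then $\partial Q$ is infinitesimally convex in its hyperplane, since its second fundamental form is a multiple of the restriction of $\ff$.

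It remains to prove (a) for $m=2$. Suppose that $\partial Q$ has a trisecant. After translating it, we may assume that it meets $\partial Q$ only transversally, in $2j\geq4$ points. Choose the origin on this line. Then $t=0$, and the line is given by $h=\ell=0$ for a linear function $\ell$. For $\epsilon>0$, set $\theta:=\ell/(\epsilon-h)$ on $Q$. Along $\partial Q$,
$$
\epsilon^2\nabla\theta=\epsilon\nabla\ell+\ell\,\nabla h .
$$
The components of this field along the outward conormal and the unit tangent of $\partial Q$ are $(\ell|\nabla h|+O(\epsilon),\epsilon\ell')$, where $\ell'$ is the derivative along $\partial Q$. Since $\ell$ and $\ell'$ have no common zeros, for small $\epsilon$ this pair is homotopic through nonvanishing pairs to $(\ell,\ell')$, which has winding number $-j$. By the Poincar\'e-Hopf theorem, the total index of $\nabla\theta$ on $Q$ is the Euler characteristic of $Q$ minus $j$, which is at most $1-j<0$.

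On the other hand, $\theta$ is a height function on the image of $Q$ under the projective transformation $x\mapsto x/(\epsilon-h(x))$. Such transformations multiply $\ff$ by a nonvanishing function, and so preserve infinitesimal convexity. Hence a small perturbation of $\ell$ makes $\theta$ generic. All zeros of $\nabla\theta$ then have index $1$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:caps}
If $\Sigma$ is compact, then it is embedded and convex. Every cap $Q$ of a generic height function is embedded, and bounds a convex body together with the convex hull of $\partial Q$.
\end{proposition}

\begin{proof}
The first statement follows from the last two lemmas. For the second, let $p$ be the critical point of $h$ in $Q$. By Lemma \ref{lem:morse}, every level set of $h$ in $Q\setminus\{p\}$ is the connected boundary of a cap. So it is embedded and convex. Thus $Q$ is embedded, and the convex hulls of its level sets fill a compact connected domain $C$, which is bounded by $Q$ and the convex hull of $\partial Q$.

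Let $q\neq p$ be an interior point of $Q$ where $\ff$ exists and is semidefinite. For each height function $h'$ near $h$, the point $q$ lies on the boundary of a cap of $h'$, which is convex and $\CC^1$ close to the level set of $h$ through $q$. So $\ff_q\geq0$ on $\ker dh'_q$, with respect to the outward normal of $C$. These kernels cover an open subset of $T_q\Sigma$. Since $\ff_q$ is semidefinite, it follows that $\ff_q\geq0$. A $\CC^{1,1}$ function whose Hessian is almost everywhere nonnegative is locally convex. Hence each point of $C$ has a convex neighborhood in $C$, and so $C$ is convex by the Tietze-Nakajima theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(ii)}\label{sec:model}

Let $\Gamma$ be as in Theorem \ref{thm:main}(ii), $\Sigma$ be its universal cover with the induced complete metric, and $\M^n_k$ be the complete simply connected $n$-manifold of constant curvature $k$. The next lemma is a $\CC^{1,1}$ version of \cite[Prop.~2.1]{ghomi}; see also \cite[Sec.~3]{ghrs}.

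\begin{lemma}\label{lem:develop}
There is a $\CC^{1,1}$ isometric immersion $\Sigma\to\M^n_k$, $x\mapsto x'$, which preserves $\ff$ and the ambient geodesic curvature of every $\CC^{1,1}$ curve in $\Sigma$.
\end{lemma}

\begin{proof}
Let $R$ be the curvature tensor of $M$, and $R_k$ be the tensor of constant curvature $k$. By continuity, $K\equiv k$ on all tangent planes of $\Gamma$. So for $Y\in T_p\Gamma$ the nonpositive quadratic form $X\mapsto\langle(R-R_k)(X,Y)Y,X\rangle$ vanishes on $T_p\Gamma$, which yields $(R-R_k)(X,Y)Y=0$ for $X\in T_p\Gamma$. As in \cite[Lem.~2.2]{ghomi}, polarization and the first Bianchi identity show that $(R-R_k)(X,Y)$ vanishes on $T_p\Gamma$. Being skew-symmetric, it vanishes on $T_pM$.

Choose a smooth orthonormal frame $e_i$ on $M$. Its dual and connection forms make up a $1$-form $\omega$ with values in the Lie algebra of the isometry group $G$ of $\M^n_k$. By the structure equations, $d\omega+\frac12[\omega,\omega]=R-R_k$. So the pullback of $\omega$ to $\Sigma$ is locally Lipschitz and satisfies the Maurer-Cartan equation almost everywhere. On a simply connected manifold any such form equals $F^{-1}dF$ for a $\CC^{1,1}$ map $F$ into $G$, by the Frobenius theorem for Lipschitz coefficients \cite{mardare}. Identifying $G$ with the orthonormal frame bundle of $\M^n_k$, we obtain a map $x\mapsto x'$ and a frame $e_i'$ along it. The correspondence $e_i\mapsto e_i'$ preserves inner products and covariant derivatives, and takes the differential of $\Sigma\to M$ to that of $x\mapsto x'$. This proves the lemma.
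\end{proof}

We regard $\M^n_k$ as $\R^n$, or as a ball in $\R^n$ via the projective model. Then Section \ref{sec:caps} applies to $\Sigma$. We need Schur's comparison theorem in the following form \cite[Thm.~3.1]{ghomi}. Suppose that a $\CC^2$ arc in $\M^2_k$ bounds a convex disk together with its chord. Then any $\CC^2$ arc in $M$ with the same length, and no larger curvature as a function of arclength, has a chord which is at least as long.

\begin{lemma}\label{lem:schur}
Let $Q$ be a cap of a generic height function, or let $Q=\Sigma$ if $\Sigma$ is compact. Then $\dist(x',y')\leq\dist_M(x,y)$ for all $x$, $y\in Q$. Furthermore, the diameter of $Q$ in $\Sigma$ is bounded by a constant $L$ which depends only on $k$ and $\diam_M(\Gamma)$.
\end{lemma}

\begin{proof}
Let $C$ be the convex body given by Proposition \ref{prop:caps}. We may assume that $x$, $y$ are distinct interior points of $Q$. Take a totally geodesic plane $\Pi$ through $x'$, $y'$, and an interior point of $C$. Then $\Pi$ is transversal to $Q$. The convex curve $\Pi\cap\partial C$ meets the hyperplane of $\partial Q$ in a connected set, if at all. So it contains a $\CC^{1,1}$ arc $\sigma$ in $Q$ from $x'$ to $y'$. We may assume that $\sigma$ either coincides with its chord, or meets it only at the end points and transversally. Let $\gamma$ be the corresponding arc in $M$.

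In the first case $\gamma$ is a geodesic, and the two distances agree. In the second case, approximate $\gamma$ in $W^{2,1}$ by smooth arcs $\gamma_j$ in $M$. Let $\sigma_j$ be the arcs in $\Pi$ which have the same speed and curvature as $\gamma_j$, start in the same direction as $\sigma$, and turn to the same side. By Lemma \ref{lem:develop}, $\sigma_j\to\sigma$ in $\CC^1$. So for large $j$, $\sigma_j$ and its chord form a simple closed curve which is locally convex, and therefore convex. Applying Schur's theorem to $\sigma_j$, $\gamma_j$, and letting $j\to\infty$, gives the first claim.

It follows that $\diam(C)\leq\diam_M(\Gamma)$. Hence $\sigma$ is no longer than a circle of radius $\diam_M(\Gamma)$ in $\M^2_k$, which gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $q$ be a maximum point of $\rho$ on $\Gamma$. By Jensen's lemma \cite[Lem.~A.3]{cil}, arbitrarily close to $q$ there is a set of positive measure where the Hessian of the $\CC^{1,1}$ function $\rho|_\Gamma$ is at most $g/2$. This Hessian equals $\nabla^2\rho-\langle\nabla\rho,\nu\rangle\ff$. So on that set
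\begin{equation}\label{eq:elliptic}
\langle\nabla\rho,\nu\rangle\,\ff\geq g/2 .
\end{equation}
In particular $\ff$ is definite somewhere. So some height function on $\Sigma$ has a strict local minimum, and therefore some generic height function $h$ has a local minimum $p$.

Suppose that $\Sigma$ is not compact. For $t>h(p)$, let $U_t$ be the component of $\{h<t\}$ which contains $p$. The values of $t$ for which $\ol U_t$ is compact form a nonempty interval $I$. If $t\in I$, then each boundary point of $U_t$ is a regular point or a strict local maximum of $h$. In either case $\ol U_t$ coincides with $\{h\leq t\}$ near that point. So $h>t$ on the boundary of some compact neighborhood of $\ol U_t$, which shows that $I$ is open. For all but countably many $t\in I$, $\ol U_t$ is a cap, and so lies within distance $L$ of $p$. Thus $\bigcup_{t\in I}U_t$ has compact closure. This union is $\Sigma$ if $\sup I=\infty$, and is $U_{\sup I}$ otherwise. Both are impossible, since $\Sigma$ is not compact and $I$ is open.

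So $\Sigma$ is compact. By Proposition \ref{prop:caps} it is embedded and convex in $\M^n_k$, and by Lemma \ref{lem:schur} the map $\Sigma\to M$ is one-to-one. Hence $\Gamma=\Sigma$ is embedded, and bounds a compact domain $\Omega$, which is $k$-flat by part (i). Convexity in $\M^n_k$ shows that $\ff$ does not change sign with respect to the outward normal $\nu$ of $\Omega$. Since $\langle\nabla\rho,\nu\rangle>0$ at $q$, \eqref{eq:elliptic} yields $\ff\geq0$. Thus $\Omega$, being $k$-flat, is locally isometric to convex bodies in $\M^n_k$. Consequently shortest curves in $\Omega$ are geodesics of $M$, and $\Omega$ is convex.
\end{proof}

\section{Total Curvature in Dimension Four}\label{sec:four}

From now on $\partial M=\emptyset$. We first record a bound which holds in all dimensions. Let $\Gamma$ be the $\CC^{1,1}$ boundary of a convex body $C$, with principal curvatures $\kappa_i\geq0$ and their elementary symmetric functions $\sigma_l$, where $\sigma_0:=1$. The outward normal exponential map of $\Gamma$ is one-to-one, and by Riccati comparison its Jacobian at distance $t$ is at least $\prod(1+t\kappa_i)$. Integration over $0\leq t\leq1$ yields
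\begin{equation}\label{eq:steiner}
\int_\Gamma\sigma_l\leq n\,\big|\{\dist(\cdot,C)\leq1\}\big|,\qquad 0\leq l\leq n-1 .
\end{equation}

In the rest of this section $n=4$, $k=0$, and $\Gamma=\partial C$ is smooth and \emph{strictly convex}, i.e., $\ff>0$. For a positive orthonormal frame $e_i$, set $\Omega_{ij}:=\langle R(\cdot,\cdot)e_j,e_i\rangle$, so that $\Omega_{ij}(e_i,e_j)=K_{ij}$. We write $\sum\pm$ for the signed sum over all permutations $(i,j,l,m)$ of $(1,2,3,4)$, and identify forms of top degree with functions. The Chern-Gauss-Bonnet integrand is
$$
P:=\tfrac18\sum\pm\,\Omega_{ij}\wedge\Omega_{lm},
$$
and we set $P_+:=\max\{P,0\}$. If $A$ is a positive definite symmetric operator on $T_pM$, with eigenvectors $e_i$ and eigenvalues $\lambda_i$, put
$$
T(A):=-\det A\sum_{i<j}\frac{K_{ij}}{\lambda_i\lambda_j}\geq0 .
$$
Finally, on a convex hypersurface with outward normal $e_1$ and principal directions $e_2$, $e_3$, $e_4$, put
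$$
B:=-(\kappa_2K_{34}+\kappa_3K_{24}+\kappa_4K_{23})\geq0 .
$$
For $A=I$ the next lemma is essentially an estimate of Gursky-LeBrun \cite[Lem.~1]{gl}.

\begin{lemma}\label{lem:algebra}
$P\det A\leq\frac5{12}\,T(A)^2$.
\end{lemma}

\begin{proof}
Pulling back the curvature $4$-tensor by $A^{-1/2}$ yields an algebraic curvature tensor with nonpositive sectional curvature, for which $P$ and $T(I)$ become $P/\det A$ and $T(A)/\det A$. So we may assume that $A=I$. Let $\RR$ be the curvature operator on $\Lambda^2=\Lambda^+\oplus\Lambda^-$, and $\tau:=T(I)=-\tr\RR$. Let $S_\pm$ be the diagonal blocks of $-\RR$, and $Z$ be an off-diagonal block. Then $\tr S_\pm=\tau/2$ by the first Bianchi identity, and
$$
2P=\tr(\RR*\RR\,*)=|S_+|^2+|S_-|^2-2|Z|^2 .
$$
Write the least eigenvalues of $S_\pm$ as $\tau/6-a_\pm$, with $a_\pm\geq0$ and unit eigenvectors $\alpha_\pm$. The bivectors $\alpha_++\alpha_-$ and $\alpha_+-\alpha_-$ are decomposable. Adding their sectional curvatures gives $a_++a_-\leq\tau/3$. Three numbers with sum zero and minimum $-a$ have sum of squares at most $6a^2$. Hence $|S_\pm|^2\leq\tau^2/12+6a_\pm^2$, and $2P\leq\tau^2/6+6(\tau/3)^2=5\tau^2/6$.
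\end{proof}

We call $f\in\CC^\infty(C)$ \emph{admissible} if $\nabla^2f>0$ on $C$ and $f=0$ on $\Gamma$. Then we set
$$
u:=\tfrac12|\nabla f|^2,\qquad w:=\max\{1-u,0\},\qquad D:=\det\nabla^2f,\qquad T:=T(\nabla^2f).
$$
The following formula is a weighted version of Chern's transgression \cite{chern}. Its interior integrand is the pullback by $\nabla f$ of a compactly supported Thom form; cf.\ \cite{mq}.

\begin{lemma}\label{lem:cgb}
For every admissible $f$,
\begin{equation}\label{eq:weighted}
\int_{\{u<1\}}\big(2D-2wT+w^2P\big)+\int_\Gamma\big(2w(2-w)\,GK-w^2B\big)=4\pi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $x_i:=\langle\nabla f,e_i\rangle$ and $\theta_i:=\nabla^2f(\cdot,e_i)$. Evaluation in an eigenbasis gives $T=-\frac14\sum\pm\,\theta_i\wedge\theta_j\wedge\Omega_{lm}$. The $3$-forms
$$
\Phi_0:=\tfrac16\sum\pm\,x_i\,\theta_j\wedge\theta_l\wedge\theta_m,\qquad
\Phi_1:=\tfrac12\sum\pm\,x_i\,\theta_j\wedge\Omega_{lm}
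$$
do not depend on the frame. The covariant exterior derivatives of $x_i$, $\theta_i$, and $\Omega_{ij}$ are $\theta_i$, $\sum_j\Omega_{ij}x_j$, and $0$ respectively. Away from the minimum point of $f$, take $e_1=\nabla f/|\nabla f|$, so that $du=|\nabla f|\,\theta_1$. Let $W:=\frac12\sum\pm\,\Omega_{j1}\wedge\theta_l\wedge\theta_m$, where the sum is restricted to $i=1$. Then
\begin{align*}
d\Phi_0&=4D+2uW, & du\wedge\Phi_0&=2uD,\\
d\Phi_1&=-2T-2uP, & du\wedge\Phi_1&=2u(W-T).
\end{align*}
For the last identity, split the sum for $T$ according to whether the index $1$ occurs in a factor $\theta$ or in the factor $\Omega$; the latter terms add up to $W$.

Let $\chi(u):=w^2$, $\beta(u):=\chi(u)/(2u)$, and $\Psi:=\beta'(u)\Phi_0-\beta(u)\Phi_1$. Then $\Psi$ is locally Lipschitz where $u>0$, and $\{u=1\}$ has measure zero, since $du\neq0$ there. The terms with $W$ cancel in $d\Psi$, and we obtain
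$$
d\Psi=(2u\beta''+4\beta')D+(2u\beta'+2\beta)T+2u\beta P=\chi''D+\chi'T+\chi P .
$$
This is the first integrand in \eqref{eq:weighted} where $u<1$, and vanishes where $u>1$. On level sets of $f$ we have $\Phi_0=4u^2GK$ and $\Phi_1=-2uB$. So on these hypersurfaces
$$
\Psi=2(u\chi'-\chi)GK+\chi B=-2w(2-w)GK+w^2B .
$$
As $t\to\min f$, the level sets $\{f=t\}$ shrink to a point, and after rescaling converge smoothly to an ellipsoid in $\R^4$. So $\int_{\{f=t\}}\Psi\to-2|\Sph^3|=-4\pi^2$. Stokes' theorem on $\{f\geq t\}$ now completes the proof.
\end{proof}

Next we choose $f$ so that $2D$ nearly equals $w^2P_+$. The idea of testing a divergence free tensor which has a sign against the solution of a Monge-Amp\`ere equation comes from Serre \cite{serre}. We use the following theorem of Guan \cite{guan}; see also \cite{az}. Let $\psi$ be a smooth positive function on a smooth compact domain in a Riemannian manifold. If some admissible function satisfies $\det\nabla^2f\geq\psi$, then some admissible function satisfies $\det\nabla^2f=\psi$.

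\begin{lemma}\label{lem:ma}
For every $\epsilon>0$ there is an admissible $f$ with $\int_C|2D-w^2P_+|\leq\epsilon$.
\end{lemma}

\begin{proof}
Let $s\leq0$ be the signed distance from $\Gamma$ in $C$. Since $\ff>0$, the Hessian of $s+s^2$ is positive definite on a collar $\{-\eta\leq s\leq0\}$, with $\eta<1/2$. For small $c>0$, a regularized maximum of $s+s^2$ and $c\rho-\eta/2$ on the collar, extended by $c\rho-\eta/2$, is admissible. Its large multiples are subsolutions for any $\psi$. So for each smooth $\psi>0$ there is an admissible $f_\psi$ with $\det\nabla^2f_\psi=\psi$. By the comparison principle, $\psi_1\leq a^4\psi_2$ implies $f_{\psi_1}\geq af_{\psi_2}$, for constants $a>0$. Thus $f_\psi$ is unique, and is continuous in $\psi$ with respect to the uniform norms.

Let $X:=\{\phi\in L^1(C):0\leq\phi\leq\max_CP_+\}$. Let $S_\delta\colon L^1(C)\to\CC^\infty(C)$, $0<\delta\leq1$, be averaging operators with smooth nonnegative kernels, which are uniformly bounded on $L^1$ and converge strongly to the identity as $\delta\to0$. Define $N_\delta\colon X\to X$ by $N_\delta(\phi):=w^2P_+$, where $w$ corresponds to $f_\psi$ with $\psi:=(S_\delta\phi+\delta)/2$.

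These $\psi$ are uniformly bounded, so all $f_\psi$ lie between $0$ and a fixed admissible function. This bounds $|\nabla f_\psi|$ on $\Gamma$, and hence on $C$ by convexity. It also bounds $\int_C|\nabla^2f_\psi|\leq\int_C\Delta f_\psi=\int_\Gamma|\nabla f_\psi|$. By Rellich's theorem, the gradients $\nabla f_\psi$ lie in a compact subset of $L^1$. So they depend continuously on $\phi$ in $L^1$, since the functions $f_\psi$ do. Consequently $N_\delta$ is continuous, and takes values in a compact set $X_0\subset X$ which is independent of $\delta$. By Schauder's theorem $N_\delta$ has a fixed point $\phi\in X_0$. For the corresponding function,
$$
2D-w^2P_+=S_\delta\phi-\phi+\delta .
$$
This tends to $0$ in $L^1$ as $\delta\to0$, since $S_\delta$ converges to the identity uniformly on $X_0$.
\end{proof}

\begin{proposition}\label{prop:four}
We have $\GG(\Gamma)\geq2\pi^2$. More precisely, for $f$ as in Lemma \ref{lem:ma},
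\begin{equation}\label{eq:defect}
\int_C\max\{2D,\,w^2P_+\}\leq12\big(\GG(\Gamma)-2\pi^2\big)+7\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
Set $a:=2D$ and $b:=w^2P_+$. By Lemma \ref{lem:algebra}, $2wT\geq2\sqrt{6ab/5}\geq\frac{13}6\min\{a,b\}$. So
$$
2D-2wT+w^2P\leq a+b-\tfrac{13}6\min\{a,b\}=\tfrac76|a-b|-\tfrac16\max\{a,b\}.
$$
Where $u\geq1$ we have $b=0$, so the right hand side is nonnegative there. The boundary integrand in \eqref{eq:weighted} is at most $2GK$. Hence $4\pi^2\leq\frac76\epsilon-\frac16\int_C\max\{a,b\}+2\GG(\Gamma)$, which is \eqref{eq:defect}. Letting $\epsilon\to0$ yields $\GG(\Gamma)\geq2\pi^2$.
\end{proof}

For the equality case we need two more facts. Replacing $f$ by $tf$ in \eqref{eq:weighted}, and letting $t\to0$, recovers the usual Chern-Gauss-Bonnet formula
\begin{equation}\label{eq:cgb}
\int_\Gamma B=\int_CP+2\big(\GG(\Gamma)-2\pi^2\big).
\end{equation}
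The second fact is an inequality of Hsiung-Minkowski type, cf.\ \cite[Sec.~4]{ghomi-pinched}, which relates $B$ to Proposition \ref{prop:einstein}.

\begin{lemma}\label{lem:minkowski}
If $\Gamma$ lies within distance $r$ of $o$, and $K\geq-\Lambda$ at points of $\Gamma$, then
$$
\Big(\int_\Gamma E(\nu,\nu)\Big)^2\leq r^2\Lambda\int_\Gamma\sigma_1\int_\Gamma B .
$$
\end{lemma}

\begin{proof}
Let $\nu_i$ and $y_i$ be the components of $\nu$ and $\nabla\rho$. On $\Gamma$, the exterior derivative of the $2$-form $\frac12\sum\pm\,\nu_iy_j\Omega_{lm}$ is a sum of two terms, which arise from differentiating $y_j$ and $\nu_i$. Take $e_1=\nu$. If $e_2$, $e_3$, $e_4$ diagonalize $\nabla^2\rho$ on $T\Gamma$, with eigenvalues $\mu_i\geq1$, then by \eqref{eq:E} the first term is
$$
\mu_2K_{34}+\mu_3K_{24}+\mu_4K_{23}\leq-E(\nu,\nu).
$$
If instead $e_2$, $e_3$, $e_4$ are principal directions, then the second term is the cyclic sum over $2,3,4$ of $\kappa_2\langle\RR(e_3\wedge e_4),*(e_2\wedge\nabla\rho)\rangle$. Both bivectors here belong to the $3$-space $e_2^\perp$. All bivectors in that space are decomposable, so the quadratic form of $-\RR$ lies between $0$ and $\Lambda$ on unit ones. By Cauchy-Schwarz, this summand is at most $r\kappa_2\sqrt{\Lambda|K_{34}|}$, and the second term is at most $r\sqrt{\Lambda\sigma_1B}$. Stokes' theorem now yields $\int_\Gamma E(\nu,\nu)\leq r\int_\Gamma\sqrt{\Lambda\sigma_1B}$, and the lemma follows.
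\end{proof}

\begin{proposition}\label{prop:stability}
Let $C_j$ be convex bodies in $M^4$ with smooth strictly convex boundaries $\Gamma_j$, which contain a convex body $C_\infty$ and converge to it in Hausdorff distance. If $\GG(\Gamma_j)\to2\pi^2$, then $C_\infty$ is flat.
\end{proposition}

\begin{proof}
Let $f_j$ be given by Lemma \ref{lem:ma} on $C_j$ with $\epsilon=1/j$. By \eqref{eq:defect}, $\int_{C_j}D_j\to0$ and $\int_{C_j}w_j^2P_+\to0$. We claim that $f_j\to0$ uniformly, by the Alexandrov-Bakelman-Pucci argument in the form used by Cabr\'e \cite{cabre}. Let $d$ bound the diameters of $C_j$, and set $\lambda_j:=-\min f_j/d^2$. For each $y\in C_j$, the function $f_j-\lambda_j\rho_y$ attains its minimum at an interior point $x$. There
$$
y=Y(x):=\exp_x\big(-\nabla f_j(x)/\lambda_j\big),\qquad 0\leq\nabla^2f_j/\lambda_j-\nabla^2\rho_y\leq\nabla^2f_j/\lambda_j .
$$
Differentiating $\nabla\rho_{Y(x)}(x)=\nabla f_j(x)/\lambda_j$ gives $dY=d\exp_x\circ(\nabla^2\rho_y-\nabla^2f_j/\lambda_j)$. So at these minimum points $|\det dY|\leq J\lambda_j^{-4}D_j$, where $J$ bounds the Jacobians of the exponential maps between points of a ball containing all $C_j$. By the area formula, $|C_\infty|\leq J\lambda_j^{-4}\int_{C_j}D_j$. Hence $\lambda_j\to0$, as claimed.

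By convexity, $\nabla f_j\to0$, and so $w_j\to1$, in the interior of $C_\infty$. Thus $P_+=0$ on $C_\infty$ by Fatou's lemma. Since $B\geq0$, \eqref{eq:cgb} now yields $\int_{\Gamma_j}B\to0$. By \eqref{eq:steiner}, $|\Gamma_j|$ and $\int_{\Gamma_j}\sigma_1$ are bounded. So $\int_{\Gamma_j}E(\nu,\nu)\to0$ by Lemma \ref{lem:minkowski}, and $\int_{C_\infty}\tr E=0$ by Proposition \ref{prop:einstein}.
\end{proof}

\begin{note}\label{note:five}
There are analogues of \eqref{eq:weighted} in all dimensions. For $n\geq5$, however, the terms which are quadratic in the curvature involve $\nabla^2f$ as well, so they cannot be balanced by an equation of the form $\det\nabla^2f=\psi(x,\nabla f)$. This is where our proof requires $n=4$.
\end{note}

\section{Total Absolute Curvature}\label{sec:absolute}

Here we prove Theorem \ref{thm:four} and Corollary \ref{cor:three}. Let $\Gamma$ be a closed $\CC^{1,1}$ hypersurface immersed in a Cartan-Hadamard manifold $M^n$, and $C$ be its convex hull. Then $C$ is a convex body, since it contains the geodesic cone from any $x\in\Gamma$ over a neighborhood in $\Gamma$ of a farthest point from $x$. Let $\Gamma_+$ be the set of points of $\Gamma$ which are mapped into $\Gamma_0=\partial C$. The first half of the next proof is Kleiner's argument \cite{kleiner}, see \cite[Prop.~6.6]{gs}, which we include for completeness.

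\begin{lemma}\label{lem:hull}
There are convex bodies $C_j\supset C$ converging to $C$, with smooth strictly convex boundaries $\Gamma_j$, such that $\limsup\GG(\Gamma_j)\leq\int_{\Gamma_+}|GK|$.
\end{lemma}

\begin{proof}
The function $d_C:=\dist(\cdot,C)$ is convex, and is locally semiconcave outside $C$. So it is locally $\CC^{1,1}$ there, and $\Gamma^t:=\{d_C=t\}$ is a $\CC^{1,1}$ convex hypersurface for $t>0$. We first show that
\begin{equation}\label{eq:kleiner}
\limsup_{t\to0}\GG(\Gamma^t)\leq\int_{\Gamma_+}|GK| .
\end{equation}
Suppose that $K\geq-\Lambda$ near $C$, and $t$ is small. Let $z$ be a twice differentiable point of $\Gamma^t$ whose nearest point $x\in C$ does not lie on $\Gamma$. We claim that some principal curvature at $z$ is at most $(\Lambda+1)t$. Otherwise, there is a smooth piece of hypersurface $S$, which lies outside $\Gamma^t$ and touches it only at $z$, with all principal curvatures $(\Lambda+1)t$ at $z$. The signed distance $s$ from $S$, negative on the side of $C$, is smooth near $x$. Furthermore $s(x)=-t$, and $s<-t$ at all other points of $C$ near $x$. By the Riccati equation, the level set $\{s=-t\}$ has principal curvatures at least $t$ at $x$. So $F:=(s+t)+(s+t)^2$ is convex on a small closed ball $V$ about $x$ which misses $\Gamma$, and is negative on $(C\cap V)\setminus\{x\}$. Choose $\delta>0$ so that $F<-\delta$ on $C\cap\partial V$. Deleting from $C$ the points of $V$ where $F>-\delta$ leaves a smaller closed convex set which contains $\Gamma$. This contradiction proves the claim.

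Hence these points $z$ contribute at most $(\Lambda+1)t\int_{\Gamma^t}\sigma_{n-2}$ to $\GG(\Gamma^t)$, which tends to $0$ by \eqref{eq:steiner}. Over the points whose nearest point lies on $\Gamma$, the normals of $\Gamma^t$ are obtained by applying the geodesic flow for time $t$ to the normals of $\Gamma$ along $\Gamma_+$ which point away from $C$. The total curvature integrand is the pullback of a smooth form on the unit tangent bundle by the normal, and the normal of $\Gamma$ is locally Lipschitz. So by the area formula these points contribute at most $\int_{\Gamma_+}|GK|+O(t)$. This proves \eqref{eq:kleiner}.

Now fix $t$. Mollify $d_C+\delta\rho$ near $\{t/2\leq d_C\leq3t\}$, using charts and a partition of unity. If the scale of mollification is sufficiently small compared to $\delta$, we obtain smooth functions $F_\delta$ with $\nabla^2F_\delta>0$. As $\delta\to0$ they converge to $d_C$ in $\CC^1$, while their Hessians remain bounded and converge almost everywhere. For $t\leq a\leq2t$ and small $\delta$, the level sets $\{F_\delta=a\}$ are strictly convex, and bound convex bodies containing $C$. By the coarea formula and dominated convergence,
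$$
\frac1t\int_t^{2t}\GG(\{F_\delta=a\})\,da\longrightarrow\frac1t\int_t^{2t}\GG(\Gamma^a)\,da .
$$
So one of these level sets has total curvature at most $t+\sup_{t\leq a\leq2t}\GG(\Gamma^a)$. Letting $t\to0$, and using \eqref{eq:kleiner}, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
By Lemma \ref{lem:hull} and Proposition \ref{prop:four},
$$
\tilde\GG(\Gamma)\geq\limsup\GG(\Gamma_j)\geq\liminf\GG(\Gamma_j)\geq2\pi^2 .
$$
If equality holds, then $C$ is flat by Proposition \ref{prop:stability}. Whenever $C$ is flat and $o\in C$, the diffeomorphism $\exp_o^{-1}$ takes $C$ isometrically to a convex body in $\R^4$. It takes $\Gamma$ to a smooth closed hypersurface with the same metric and second fundamental form. So, by the Chern-Lashof theorem, $\tilde\GG(\Gamma)=2\pi^2$ if and only if $\Gamma$ is embedded as $\partial C$. This gives both directions of the equality statement.
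\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
By the Gauss equation, the Gauss-Bonnet theorem, and \eqref{eq:E},
$$
\GG(\Gamma_j)=4\pi-k|\Gamma_j|+\int_{\Gamma_j}E(\nu,\nu).
$$
Furthermore $|\Gamma_j|\geq|\Gamma_0|$, since the nearest point projection to $C$ is $1$-Lipschitz and maps $\Gamma_j$ onto $\Gamma_0$. So Lemma \ref{lem:hull} yields
$$
\tilde\GG(\Gamma)\geq4\pi-k|\Gamma_0|+\int_{\Gamma\setminus\Gamma_+}|GK|+\limsup\int_{\Gamma_j}E(\nu,\nu).
$$
This gives the inequality. If equality holds, then the last two terms vanish. So $C$ is $k$-flat, by Proposition \ref{prop:einstein} and \eqref{eq:steiner}, and $GK=0$ almost everywhere on $\Gamma\setminus\Gamma_+$. On $\Gamma_+$ we have $GK\geq0$ almost everywhere, since there $\Gamma$ touches the boundary of a convex body from the inside. Thus $\Gamma$ is infinitesimally convex, and Theorem \ref{thm:main}(ii) shows that it is embedded and bounds a $k$-flat convex body. The converse follows from the Gauss equation and the Gauss-Bonnet theorem.
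\end{proof}

\begin{thebibliography}{99}

\bibitem{az} A. Atallah and C. Zuily, \emph{Monge-Amp\`ere equations relative to a Riemannian metric}, Trans. Amer. Math. Soc. \textbf{349} (1997), 3989--4006.

\bibitem{bgs} W. Ballmann, M. Gromov, and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem{borbely} A. Borb\'ely, \emph{On the total curvature of convex hypersurfaces in hyperbolic spaces}, Proc. Amer. Math. Soc. \textbf{130} (2002), 849--854.

\bibitem{cabre} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{50} (1997), 623--665.

\bibitem{cgw} S. Chen, M. Ghomi, and P. Wang, \emph{The isoperimetric inequality and CMC hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2609.20517.

\bibitem{chern} S.-S. Chern, \emph{On the curvatura integra in a Riemannian manifold}, Ann. of Math. \textbf{46} (1945), 674--684.

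\bibitem{cl} S.-S. Chern and R. K. Lashof, \emph{On the total curvature of immersed manifolds}, I, Amer. J. Math. \textbf{79} (1957), 306--318; II, Michigan Math. J. \textbf{5} (1958), 5--12.

\bibitem{cil} M. G. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{croke} C. B. Croke, \emph{A sharp four dimensional isoperimetric inequality}, Comment. Math. Helv. \textbf{59} (1984), 187--192.

\bibitem{dl} M. do Carmo and E. Lima, \emph{Isometric immersions with semi-definite second quadratic forms}, Arch. Math. \textbf{20} (1969), 173--175.

\bibitem{dw} M. do Carmo and F. Warner, \emph{Rigidity and convexity of hypersurfaces in spheres}, J. Differential Geom. \textbf{4} (1970), 133--144.

\bibitem{federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

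\bibitem{ghomi} M. Ghomi, \emph{Convexity and rigidity of hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2308.15454.

\bibitem{ghomi-nullity} M. Ghomi, \emph{Isoperimetric and total curvature inequalities in Cartan-Hadamard manifolds with nullity}, arXiv:2605.24638.

\bibitem{ghomi-pinched} M. Ghomi, \emph{Total curvature and isoperimetric inequalities in pinched Cartan-Hadamard manifolds}, arXiv:2608.12020.

\bibitem{ghomi-convexity} M. Ghomi, \emph{Convexity of hypersurfaces in Riemannian manifolds}, arXiv:2612.11645.

\bibitem{ghrs} M. Ghomi, J. A. Hoisington, M. Raffaelli, and J. I. Stavroulakis, \emph{Total absolute curvature and rigidity of surfaces in Cartan-Hadamard manifolds}, arXiv:2604.25024.

\bibitem{gs} M. Ghomi and J. Spruck, \emph{Total curvature and the isoperimetric inequality in Cartan-Hadamard manifolds}, J. Geom. Anal. \textbf{32} (2022), Paper No. 50.

\bibitem{gs-rigidity} M. Ghomi and J. Spruck, \emph{Rigidity of nonpositively curved manifolds with convex boundary}, arXiv:2210.05588.

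\bibitem{gst} M. Ghomi and J. I. Stavroulakis, \emph{Total curvature of convex hypersurfaces in Cartan-Hadamard manifolds}, arXiv:2601.13280.

\bibitem{gw} R. E. Greene and H. Wu, \emph{Gap theorems for noncompact Riemannian manifolds}, Duke Math. J. \textbf{49} (1982), 731--756.

\bibitem{guan} B. Guan, \emph{The Dirichlet problem for Monge-Amp\`ere equations in non-convex domains and spacelike hypersurfaces of constant Gauss curvature}, Trans. Amer. Math. Soc. \textbf{350} (1998), 4955--4971.

\bibitem{gl} M. J. Gursky and C. LeBrun, \emph{On Einstein manifolds of non-negative sectional curvature}, Ann. Global Anal. Geom. \textbf{17} (1999), 315--328.

\bibitem{kleiner} B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. \textbf{108} (1992), 37--47.

\bibitem{mardare} S. Mardare, \emph{On systems of first order linear partial differential equations with $L^p$ coefficients}, Adv. Differential Equations \textbf{12} (2007), 301--360.

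\bibitem{mq} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology \textbf{25} (1986), 85--110.

\bibitem{openai} OpenAI, \emph{Generalized Cartan-Hadamard isoperimetry and Euclidean equality rigidity}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{sacksteder} R. Sacksteder, \emph{On hypersurfaces with no negative sectional curvatures}, Amer. J. Math. \textbf{82} (1960), 609--630.

\bibitem{schoen} R. Schoen, \emph{The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl. Math. \textbf{41} (1988), 317--392.

\bibitem{ss} V. Schroeder and M. Strake, \emph{Local rigidity of symmetric spaces of nonpositive curvature}, Proc. Amer. Math. Soc. \textbf{106} (1989), 481--487.

\bibitem{serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

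\bibitem{ws} T. J. Willmore and B. A. Saleemi, \emph{The total absolute curvature of immersed manifolds}, J. London Math. Soc. \textbf{41} (1966), 153--160.

\end{thebibliography}

\end{document}
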